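\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{microtype}

\title{The Magnus representation of a closed surface of genus two is faithful}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tor}{\mathcal{I}}
\newcommand{\bwedge}{\textstyle{\bigwedge}}
\newcommand{\form}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Mag}{Mag}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}

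\begin{document}
\maketitle

\begin{abstract}
We prove that the Magnus representation of the Torelli group of a closed surface of genus $2$ is faithful. From this we determine the kernel of the classical Magnus representation in genus $2$, which solves that case of a problem of Morita. In every genus $g\geq 2$ we prove that the kernel of the reduced Magnus representation is not the normal closure of a finite set. We also answer a question of Church and Farb about their Johnson-type homomorphism. Faithfulness is proved by Nielsen reduction on a Bruhat--Tits tree. The other results use a computation of the action of point-pushing maps on the universal abelian cover.
\end{abstract}

\section{Introduction}

\noindent
\textbf{The closed surface.}
Fix $g\geq 2$. Let $S$ be a compact oriented surface of genus $g$ with one boundary component, and let $\overline S$ be the closed surface obtained by capping it off. Put $\Gamma=\pi_1(S)$, $\pi=\pi_1(\overline S)$ and $H=H_1(S;\Z)$. We write $\Gamma^2=[\Gamma,\Gamma]$ and $\Gamma^3=[\Gamma^2,\Gamma^2]$, and likewise $\pi^2$ and $\pi^3$. The mapping class groups of $S$, of $\overline S$ with a marked point, and of $\overline S$ are $\Mod_{g,1}$, $\Mod_{g,*}$ and $\Mod_g$. We write $\Tor_{g,1}$ and $\Tor_g$ for the Torelli groups of $S$ and $\overline S$.

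The classical \emph{Magnus representation} $\Tor_{g,1}\to\GL_{2g}(\Z H)$, which goes back to \cite{Ma}, has kernel
\[\Mag_g=\ker\big(\Mod_{g,1}\to\Aut(\Gamma/\Gamma^3)\big).\]
Morita \cite[Problem 6.24]{Mo} asked for a determination of this kernel. Suzuki \cite{Su1,Su2} showed that it is nontrivial for all $g\geq 2$, and Church and Farb \cite{CF} showed that its abelianization has infinite rank. To our knowledge it has not been determined for any $g\geq 2$.

There is also a version for the closed surface (see for example \cite{DM}). The group $A=\pi^2/\pi^3$ is the first homology of the universal abelian cover of $\overline S$. If $K$ is the field of fractions of $\Z H$, then $V=A\otimes_{\Z H}K$ has dimension $2g-2$. An element of $\Tor_g$ lifts to the cover, uniquely up to a deck transformation, and so we obtain the \emph{closed Magnus representation}
\[\bar r\colon \Tor_g\to\GL(V)/H.\]
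Our main result is that in genus two this representation loses no information.

\begin{theorem}\label{thm:closed}
For $g=2$ the representation $\bar r$ is faithful, and the natural map $\Mod_2\to\Out(\pi/\pi^3)$ is injective.
\end{theorem}

Both assertions fail for every $g\geq 3$, as follows easily from Suzuki's examples. The proof of Theorem~\ref{thm:closed} also controls traces, which gives the following.

\begin{corollary}\label{cor:cyclic}
If $f\in\Tor_2$ is not a power of a Dehn twist, then there is a finite cyclic cover of $\overline S$ on whose first homology the lifts of $f$ have an eigenvalue off the unit circle.
\end{corollary}

For pseudo-Anosov classes in any genus, the existence of some finite cover with this property was conjectured by McMullen and proved by Liu \cite{Li}; see also Hadari \cite{Ha}.

The closest earlier work is that of Church and Pixton \cite{CP}. They used traces to show that the Magnus images of two positive separating multitwists either commute or generate a free group. We need to control arbitrarily many twists at once. The idea is to let them act on the tree of $\SL_2(K)$ and to simplify the generating set by conjugations, as in Nielsen's method. This process can fail only if conjugates of two different generators fix a common vertex. We rule that out by a computation in ordinary homology, which conjugation in the Torelli group does not affect.

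\bigskip
\noindent
\textbf{The Magnus kernel in genus two.}
The module $A$ carries the Reidemeister pairing $\form{u}{v}=\sum_{h\in H}(u\cdot hv)\,h$, where the dot is the algebraic intersection number in the cover. Since $\pi^2$ is free, $\pi^3/[\pi^2,\pi^3]\cong\bwedge^2_{\Z}A$. So there is a unique homomorphism
\[\beta\colon\pi^3\to\Z H\qquad\text{with}\qquad \beta([u,v])=\form{u}{v}-\form{v}{u}\quad\text{for } u,v\in\pi^2.\]
Regard $\pi$ as the point-pushing subgroup of $\Mod_{g,*}$.

\begin{theorem}\label{thm:kernel}
The map $\Mod_{2,1}\to\Mod_{2,*}$ restricts to an isomorphism from $\Mag_2$ onto $\{\gamma\in\pi^3:\beta(\gamma)=0\}$.
\end{theorem}

Church and Farb proved their theorem for $g\geq 3$ by means of a Johnson-type homomorphism
\[\Psi\colon\Mag_g\to\Hom\big(\Gamma^2/\Gamma^3,\bwedge^2(\Gamma^2/\Gamma^3)\big).\]
They treated $g=2$ by a different argument, and asked in \cite[Section 3]{CF} whether $\Psi$ vanishes on $\Mag_2$. It does not.

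\begin{theorem}\label{thm:psi}
The image of $\Psi$ has infinite rank for $g=2$, as it does for $g\geq 3$.
\end{theorem}

\medskip
\noindent
\textbf{Normal generation.}
A normal subgroup that is not finitely generated may still be the normal closure of a finite set. We rule this out in every genus for the two groups
\[\Mag_g^+=\ker\big(\Mod_{g,1}\to\Aut(\Gamma^2/\Gamma^3)\big),\qquad
\Mag_{g,*}=\ker\big(\Mod_{g,*}\to\Aut(\pi/\pi^3)\big).\]
The first is the kernel of the \emph{reduced} Magnus representation, that is, of the action on the absolute homology of the universal abelian cover of $S$.

\begin{theorem}\label{thm:normal}
Let $g\geq 2$. Each of $\Mag_g^+$ and $\Mag_{g,*}$ has a homomorphism onto a free abelian group of infinite rank that is invariant under conjugation by the ambient mapping class group. In particular, neither is the normal closure of a finite set.
\end{theorem}

It follows that the images of the mapping class groups in $\Aut(\Gamma^2/\Gamma^3)$ and $\Aut(\pi/\pi^3)$ are not finitely presented. For $g\geq 3$ the group $\Tor_{g,1}$ is finitely generated \cite{Jo}, so its image under the reduced Magnus representation is a finitely generated linear group that is not finitely presented.

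The link between point-pushing and the Reidemeister pairing is taken from Putman \cite{Pu} and Minahan--Putman \cite{MP}. The latter use it to show that $H_1(\Mod_{g,*};A\otimes\Q)$ is infinite-dimensional for $g\geq 4$, and Theorem~\ref{thm:normal} has the same source. We do not determine $\Mag_g$ for $g\geq 3$, and we do not decide whether $\Mag_g$ itself is the normal closure of a finite set.

\section{Defining the representations}\label{sec:def}

Let $R=\Z H$. This is a unique factorization domain, with augmentation ideal $I$ and with an involution given by $\bar h=h^{-1}$ for $h\in H$. We write $[\gamma]\in H$ for the class of $\gamma\in\Gamma$. Commutators are $[a,b]=aba^{-1}b^{-1}$.

Choose the basepoint on $\partial S$, and let $\omega\in\Gamma^2$ be the boundary loop. Let $Y\to S$ be the universal abelian cover, and let $M$ be the first homology of $Y$ relative to the preimage of the basepoint. Each $\gamma\in\Gamma$ lifts to a class $\tilde\gamma\in M$, and the lifts of a free basis of $\Gamma$ form an $R$-basis of $M$. The boundary map $\partial\colon M\to R$ has image $I$, and
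\[\widetilde{\gamma\delta}=\tilde\gamma+[\gamma]\tilde\delta,\qquad \partial\tilde\gamma=[\gamma]-1.\]
Put
\[B=\ker\partial=H_1(Y)=\Gamma^2/\Gamma^3,\qquad W=R\tilde\omega,\qquad\text{so that}\quad A=B/W.\]
Two elements $\gamma,\delta\in\Gamma$ agree in $\Gamma/\Gamma^3$ exactly when $\tilde\gamma=\tilde\delta$. They agree in $\pi/\pi^3$ exactly when $\tilde\gamma-\tilde\delta\in W$. For $a,b\in\Gamma$ we have
\begin{equation}\label{eq:comm}
\widetilde{[a,b]}=(1-[b])\,\tilde a+([a]-1)\,\tilde b.
\end{equation}
Hence $B\subset IM$, and in a standard basis the coordinates of $\tilde\omega$ generate $I$. These coordinates have no common factor, so $M/W$ and $A$ are torsion-free $R$-modules. The ranks of $M$, $B$ and $A$ are $2g$, $2g-1$ and $2g-2$.

The group $\Mod_{g,1}$ acts on $M$ by $f(\tilde\gamma)=\widetilde{f(\gamma)}$. This action is semilinear with respect to the action on $R$, commutes with $\partial$, and fixes $\tilde\omega$. Its kernel is $\Mag_g$, and its restriction to $\Tor_{g,1}$ is the Magnus representation.

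The formula $\form{x}{y}=\sum_h(x\cdot hy)\,h$ defines a pairing $M\times M\to R$, once the endpoints of $y$ have been moved slightly along the boundary. With a suitable orientation of $\omega$ and a suitable convention for Dehn twists, it has the following properties \cite[Sections 3 and 4]{CP}.
\begin{enumerate}
\item[(F1)] $\form{rx}{sy}=r\bar s\form{x}{y}$. Modulo $I$ the pairing is the intersection form on $M/IM=H$. In particular it is nondegenerate over $K$.
\item[(F2)] The pairing is preserved by $\Tor_{g,1}$.
\item[(F3)] If $x\in B$ or $y\in B$, then $\form{y}{x}=-\overline{\form{x}{y}}$.
\item[(F4)] $\form{x}{\tilde\omega}=\partial x$.
\item[(F5)] If $c$ is a separating simple closed curve and $\tilde c\in B$ is a lift, then $\form{\tilde c}{\tilde c}=0$ and $T_c(x)=x+\form{x}{\tilde c}\,\tilde c$.
\end{enumerate}
By (F3) and (F4), $\tilde\omega$ is orthogonal to $B$ on both sides. Since $B\otimes K$ is a hyperplane, (F1) gives
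\begin{equation}\label{eq:perp}
\{u\in M\otimes K:\form{u}{B}=0\}=K\tilde\omega.
\end{equation}
So the pairing descends to $A$, where it is the Reidemeister pairing, and it is nondegenerate on $V$. Also $\form{B}{B}\subset I^2$.

Finally, we recall the exact sequences
\[1\to\langle T_\omega\rangle\to\Mod_{g,1}\to\Mod_{g,*}\to 1,\qquad
1\to\pi\to\Mod_{g,*}\to\Mod_g\to 1.\]
The first is central. In the second, $\Mod_{g,*}$ is a subgroup of $\Aut(\pi)$ and $\pi$ is the group of inner automorphisms \cite{FM}. Conjugation by $\gamma\in\pi$ acts on $V$ as the scalar $[\gamma]$, so the action of $\Tor_{g,1}$ on $V$ induces $\bar r$.

\section{Proving faithfulness in genus two}\label{sec:faithful}

We begin with a freeness criterion. It is an instance of Nielsen's method for groups acting on trees (compare \cite{We}), and we give a complete proof. Trees are simplicial, and actions have no inversions.

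\begin{lemma}\label{lem:tree}
Let the free group $F$ on $x_1,\dots,x_m$, with $m\geq 2$, act on a tree $X$. Suppose that
\begin{enumerate}
\item[(i)] $\Fix(x_i)$ is nonempty and equals $\Fix(x_i^k)$ for all $i$ and all $k\neq 0$;
\item[(ii)] for $i\neq j$, no conjugate of $x_i$ has a common fixed vertex with a conjugate of $x_j$.
\end{enumerate}
Then the action is faithful, and every element of $F$ that fixes a vertex is conjugate to a power of some $x_i$.
\end{lemma}

\begin{proof}
Consider the bases $y_1,\dots,y_m$ of $F$ in which each $y_i$ is conjugate to $x_i$. For such a basis the subtrees $X_i=\Fix(y_i)$ are nonempty and pairwise disjoint. Choose one that minimizes the positive integer $L=\sum_{i<j}d(X_i,X_j)$. Let $e_{ij}$ be the first edge of the shortest path from $X_i$ to $X_j$. We claim that
\begin{equation}\label{eq:reduced}
y_i^k\,e_{ij}\neq e_{il}\qquad\text{for all } j,l\neq i\text{ and all } k\neq 0.
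\end{equation}
Suppose instead that $y_i^ke_{ij}=e_{il}$. Then $e_{ij}$ and $e_{il}$ start at the same vertex $p\in X_i$, and they are distinct by (i). Let $J=\{s\neq i:e_{is}=e_{ij}\}$, so that $j\in J$ and $l\notin J$. Replace $y_s$ by $y_i^ky_sy_i^{-k}$ for all $s\in J$. This is another basis of the same kind, in which $X_s$ has been replaced by $y_i^kX_s$ for $s\in J$.

The terms of $L$ with both indices in $J$, or both outside $J$, do not change. If $s\in J$ and $s'\notin J$, then $e_{ij}$ separates $X_s$ from $X_{s'}$. Since $y_i$ fixes $p$,
\[d(y_i^kX_s,X_{s'})\leq d(X_s,p)+d(p,X_{s'})=d(X_s,X_{s'}).\]
For $(s,s')=(j,l)$ the inequality is strict, because the shortest paths from $p$ to $y_i^kX_j$ and to $X_l$ both begin with $e_{il}$. So $L$ has decreased. This contradiction proves \eqref{eq:reduced}.

An element that is not conjugate to a power of any $y_i$ is conjugate to a word $y=y_{i_1}^{k_1}\cdots y_{i_n}^{k_n}$ with $n\geq 2$, all $k_s\neq 0$, and cyclically consecutive indices distinct. Extend $i_s$ and $k_s$ periodically to all $s\in\Z$. Define $g_0=1$ and $g_s=g_{s-1}y_{i_s}^{k_s}$, and put
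\[C_s=g_{s-1}X_{i_s}=g_sX_{i_s}.\]
Consecutive subtrees $C_s$ are disjoint. The shortest paths from $C_s$ to $C_{s-1}$ and to $C_{s+1}$ begin with the edges $g_{s-1}e_{i_si_{s-1}}$ and $g_{s-1}y_{i_s}^{k_s}e_{i_si_{s+1}}$, which are distinct by \eqref{eq:reduced}. Joining these paths by geodesics inside the $C_s$ therefore gives a bi-infinite path without backtracking. Since $yC_s=C_{s+n}$, the element $y$ translates this line nontrivially, and so fixes no vertex. Finally, a nonzero power of $y_i$ acts nontrivially, since its fixed set is $X_i\neq X$.
\end{proof}

Now let $g=2$. A separating curve $c\subset S$ that is essential in $\overline S$ bounds a one-holed torus in $S$. The homology of this torus is a rank two summand $U_c\subset H$, and $\{U_c,U_c^\perp\}$ is called the \emph{splitting} of $c$. Note that $U_{f(c)}=U_c$ for $f\in\Tor_{2,1}$. For $w\in\Hom(H,\Z)$, let $w_*\colon R\to\Z[t^{\pm1}]$ be given by $h\mapsto t^{w(h)}$.

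\begin{lemma}\label{lem:pairing}
Let $c$ and $c'$ have different splittings. There is a nonzero quadratic form $q$ on $\Hom(H,\Z)$, depending only on $U_c$ and $U_{c'}$, such that for every $w$
\[w_*\form{\tilde c}{\tilde c'}\equiv\pm\, q(w)\,(t-1)^2 \pmod{(t-1)^3}.\]
\end{lemma}

\begin{proof}
We write $H$ additively in this proof. Let $P$ and $P'$ be the orthogonal projections of $H$ onto $U=U_c$ and $U'=U_{c'}$. Let $e\in H$ be the class with $w(x)=x\cdot e$ for all $x$, and put $q(w)=Pe\cdot P'e$.

The curve $c$ is freely homotopic to $[a,b]^{\pm1}$, where $a$ and $b$ represent a basis of $U$ with $a\cdot b=1$. Choose $a',b'$ for $c'$ in the same way. By \eqref{eq:comm} and (F1), modulo $(t-1)^3$ the element $w_*\form{\tilde c}{\tilde c'}$ is $\pm(t-1)^2$ times the intersection number
\[\big(w(a)b-w(b)a\big)\cdot\big(w(a')b'-w(b')a'\big).\]
Since $w(a)b-w(b)a=Pe$, and likewise for $P'$, this number is $q(w)$.

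Suppose that $q$ vanishes identically. The projections are self-adjoint, so polarizing gives $x\cdot(PP'-P'P)y=0$ for all $x,y\in H$. Hence $P$ and $P'$ commute, and $U$ is the orthogonal direct sum of $U\cap U'$ and $U\cap U'^\perp$. These summands cannot both have rank one, since $U$ is not isotropic. So $U=U'$ or $U=U'^\perp$, contrary to the hypothesis.
\end{proof}

We use the theorem of Mess \cite{Me} that $\Tor_2$ is freely generated by the Dehn twists about a family of separating curves containing exactly one curve for each splitting. Represent these curves in $S$. By (F5), the twist about each of them acts on the plane $V$ as a unipotent map
\[\tau_c=1+N_c,\qquad N_c(x)=\form{x}{\tilde c}\,\tilde c,\qquad N_c^2=0.\]
Sending each free generator $T_c$ to $\tau_c$ defines a homomorphism $\rho\colon\Tor_2\to\SL(V)$ that lifts $\bar r$. The trace of a product of the $N_c$ is a cyclic product of pairings. Expanding a word in the $\tau_c$, we find as in \cite[Section 4]{CP} that
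\begin{equation}\label{eq:trace}
\tr\rho(f)\in 2+I^4\qquad\text{for all } f\in\Tor_2.
\end{equation}

\begin{theorem}\label{thm:rho}
The homomorphism $\rho$ is injective. If $f\in\Tor_2$ is not a power of a Dehn twist, then $\tr\rho(f)$ is not constant.
\end{theorem}

\begin{proof}
Given $f$, choose $m\geq 2$ of the free generators, say $T_{c_1},\dots,T_{c_m}$, so that the group $F$ they generate contains $f$. Let $q_{ij}$ be the quadratic form attached to $c_i$ and $c_j$ by Lemma~\ref{lem:pairing}. There are finitely many of these and each is nonzero, so we can choose $w\in\Hom(H,\Z)$ with $q_{ij}(w)\neq 0$ for all $i\neq j$.

For nonzero $r\in R$, let $\deg r$ be the maximum of $w$ on the support of $r$. Since $R$ is a domain graded by $w$, the function $-\deg$ extends to a discrete valuation on $K$. It is trivial on $\Q$. Let $X$ be the tree of homothety classes of lattices in $V$ for this valuation \cite[Chapter II, \S1]{Se}. An element of $\SL(V)$ fixes a vertex exactly when it preserves a lattice, and this happens exactly when its trace has degree at most $0$. We check the hypotheses of Lemma~\ref{lem:tree} for the action of $F$ on $X$ through $\rho$.

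For (i), each $\tau_c$ has trace $2$ and so fixes a vertex. The map $\tau_c^k=1+kN_c$ preserves a lattice $\Lambda$ exactly when $kN_c\Lambda\subset\Lambda$. This condition does not depend on $k\neq 0$, because $k$ is a unit of the valuation ring.

For (ii), let $i\neq j$. Conjugates of $\tau_{c_i}$ and $\tau_{c_j}$ by elements of $\rho(F)$ have the form $\tau_c$ and $\tau_{c'}$, where $c$ and $c'$ are images of $c_i$ and $c_j$ under elements of $\Tor_{2,1}$. Thus $U_c=U_{c_i}$ and $U_{c'}=U_{c_j}$. Put $p=\form{\tilde c}{\tilde c'}$. By Lemma~\ref{lem:pairing} and the choice of $w$, the Laurent polynomial $w_*p$ is nonzero and vanishes at $t=1$. So $w$ takes at least two values on the support of $p$. The degree of $p\bar p$ is the difference between the largest and the smallest of these values, so it is positive. By (F3),
\[\tr(\tau_c\tau_{c'})=2+\form{\tilde c}{\tilde c'}\form{\tilde c'}{\tilde c}=2-p\bar p.\]
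Hence $\tau_c\tau_{c'}$ fixes no vertex, which proves (ii).

By Lemma~\ref{lem:tree}, $\rho$ is injective on $F$. If $f$ is not a power of a Dehn twist, the same lemma shows that $\rho(f)$ fixes no vertex, so its trace has positive degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
If $\bar r(f)=1$, then $\rho(f)$ is a scalar $h\in H$ with $h^2=\det\rho(f)=1$. So $h=1$, and $f=1$ by Theorem~\ref{thm:rho}. If $f\in\Mod_2$ is trivial in $\Out(\pi/\pi^3)$, then $f\in\Tor_2$ and some lift of $f$ to $\Mod_{2,*}$ acts trivially on $A$. Hence $\bar r(f)=1$, and again $f=1$.
\end{proof}

To see that the theorem fails for $g\geq 3$, take a nontrivial element of $\Mag_2$ and extend it by the identity to the closed surface of genus $g$. The extension acts trivially on $\pi/\pi^3$, and it is nontrivial in $\Mod_g$ by \cite[Theorem 3.18]{FM}.

\begin{proof}[Proof of Corollary~\ref{cor:cyclic}]
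Write $\theta=\tr\rho(f)=\sum n_hh$. Let $\chi$ be a nontrivial character of $H$ of finite order. Since $H_*(H;\C_\chi)=0$, we have $A\otimes_R\C_\chi\cong H_1(\overline S;\C_\chi)$. This is a two-dimensional summand of the homology of the cyclic cover defined by $\chi$. One lift of $f$ acts on it with determinant $1$ and trace $\chi(\theta)$, and the other lifts differ from this one by roots of unity. So it is enough to find $\chi$ with $|\chi(\theta)|>2$.

Suppose there is none. By density, $|\chi(\theta)|\leq 2$ for all unitary characters, so $\sum n_h^2\leq 4$ by Parseval's identity. By \eqref{eq:trace} we have $\sum n_h=2$, so $\sum n_h^2$ is $2$ or $4$. In the first case $\theta$ is a sum of two elements of $H$. In the second case $|\chi(\theta)|=2$ identically, so $\theta\bar\theta=4$, and comparing extreme terms shows that $\theta$ has a single term. In either case $\theta=h+h'$ for some $h,h'\in H$. Applying $(t\,d/dt)^2$ to $w_*\theta$ at $t=1$ and using \eqref{eq:trace}, we get $w(h)^2+w(h')^2=0$ for every $w$. Thus $\theta=2$, contradicting Theorem~\ref{thm:rho}.
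\end{proof}

\section{Computing the kernels}\label{sec:kernels}

We return to arbitrary $g\geq 2$.

\begin{lemma}\label{lem:z}
For $f\in\Mod_{g,1}$ the following are equivalent.
\begin{enumerate}
\item[(a)] $f$ acts trivially on $B$; that is, $f\in\Mag_g^+$.
\item[(b)] $f$ acts trivially on $\pi/\pi^3$.
\item[(c)] $f\in\Tor_{g,1}$, and there is $z\in R$ with $f(x)=x+z\,(\partial x)\,\tilde\omega$ for all $x\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly (c) implies (b). Assume (b). Then $f\in\Tor_{g,1}$ and $f(x)=x+\varphi(x)\tilde\omega$ for some $R$-linear map $\varphi\colon M\to R$. For $x\in M$ and $y\in B$, (F2) and (F4) give
\[\form{x}{y}=\form{fx}{fy}=\form{x}{y}+\overline{\varphi(y)}\,\partial x.\]
So $\varphi$ vanishes on $B$, which is (a).

Assume (a). Since $f$ is semilinear and $B$ is nonzero and torsion-free, $f\in\Tor_{g,1}$. As $f-1$ vanishes on $\ker\partial$, there is $u\in M\otimes K$ with $f(x)=x+(\partial x)u$. For $y\in B$ we have $\form{x}{y}=\form{fx}{y}$, so $\form{u}{y}=0$. By \eqref{eq:perp}, $u=z\tilde\omega$ with $z\in K$. Since $f$ preserves $M$, we have $zI^2\subset R$. The ideal $I^2$ contains two coprime elements, so $z\in R$.
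\end{proof}

Thus $\Mag_g^+$ is the preimage of $\Mag_{g,*}$ in $\Mod_{g,1}$, and (c) defines a homomorphism
\[z\colon\Mag_g^+\to R\qquad\text{with kernel }\Mag_g.\]
By (F4) and (F5) we have $z(T_\omega)=1$. By semilinearity,
\begin{equation}\label{eq:equiv}
z(\phi f\phi^{-1})=\phi_*\,z(f)\qquad\text{for all }\phi\in\Mod_{g,1}.
\end{equation}

For $u\in\Gamma^2$, let $P_u\in\Tor_{g,1}$ be a mapping class that induces $\gamma\mapsto u\gamma u^{-1}$ on $\pi$. It is unique up to a power of $T_\omega$.

\begin{proposition}\label{prop:push}
Let $u,v\in\Gamma^2$. Then $P_u(y)=y-\form{y}{\tilde u}\,\tilde\omega$ for all $y\in B$, and
\[z([P_u,P_v])=\form{\tilde v}{\tilde u}-\form{\tilde u}{\tilde v}.\]
\end{proposition}

\begin{proof}
The lift of $u\gamma u^{-1}$ is $\tilde\gamma-(\partial\tilde\gamma)\tilde u$. Hence
\[P_u(x)=x-(\partial x)\,\tilde u+\varphi_u(x)\,\tilde\omega\]
for some $R$-linear map $\varphi_u\colon M\to R$. For $x\in M$ and $y\in B$, (F2) and (F4) give
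\[\form{x}{y}=\form{P_ux}{P_uy}=\form{x}{y}-(\partial x)\form{\tilde u}{y}+\overline{\varphi_u(y)}\,\partial x.\]
So $\varphi_u(y)=-\form{y}{\tilde u}$ by (F3), which is the first assertion. Next,
\[P_uP_v(x)=x-(\partial x)(\tilde u+\tilde v)+\big(\varphi_u(x)+\varphi_v(x)-(\partial x)\varphi_u(\tilde v)\big)\,\tilde\omega.\]
Exchanging $u$ and $v$ and subtracting, we get
\[P_uP_v(x)-P_vP_u(x)=\big(\form{\tilde v}{\tilde u}-\form{\tilde u}{\tilde v}\big)(\partial x)\,\tilde\omega.\]
Replacing $x$ by $(P_vP_u)^{-1}x$ does not change $\partial x$, and gives the second assertion.
\end{proof}

Every element of $\pi^3$ is a product of commutators of elements of $\pi^2$. Consequently, if $f\in\Mod_{g,1}$ induces conjugation by $\gamma\in\pi^3$, then
\begin{equation}\label{eq:zbeta}
z(f)\in-\beta(\gamma)+\Z.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
The map is injective on $\Mag_2$ because $z(T_\omega)=1$. Let $f\in\Mag_2$. By Theorem~\ref{thm:closed} its image in $\Mod_2$ is trivial, so $f$ induces conjugation by some $\gamma\in\pi$. This conjugation is trivial on $\pi/\pi^3$. It acts on the nonzero torsion-free module $A$ as the scalar $[\gamma]$, so $\gamma\in\pi^2$. It then acts on $M/W$ by $x\mapsto x-(\partial x)\tilde\gamma$. Since $M/W$ is torsion-free, $\tilde\gamma=0$ in $A$; that is, $\gamma\in\pi^3$. Now \eqref{eq:zbeta} shows that $\beta(\gamma)\in\Z$. But $\beta$ takes values in $I^2$, so $\beta(\gamma)=0$.

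Conversely, let $\gamma\in\pi^3$ with $\beta(\gamma)=0$, and let $f\in\Mod_{2,1}$ induce conjugation by $\gamma$. By \eqref{eq:zbeta}, $z(f)$ is an integer $n$. Then $fT_\omega^{-n}$ lies in $\Mag_2$ and maps to $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Every nontrivial $h\in H$ is the $d$th power of a primitive element for a unique $d\geq 1$, called its divisibility. Define $\sigma\colon R\to\bigoplus_{d\geq 1}\Z$ by letting the $d$th coordinate of $\sigma(r)$ be the sum of the coefficients of $r$ at the elements of divisibility $d$. Then $\sigma$ vanishes on $\Z$ and is invariant under all automorphisms of $H$. By \eqref{eq:equiv}, the homomorphism $\sigma\circ z$ is invariant under conjugation by $\Mod_{g,1}$. It kills $T_\omega$, so it descends to $\Mag_{g,*}$. Its image is free abelian, and we must show that the rank is infinite.

Choose $u,v\in A$ with $p=\form{u}{v}\neq 0$. Choose an element $h_0$ in the support of $p$, with coefficient $n$, and a primitive element $k\in H$. Put $p_d=k^dh_0^{-1}p=\form{k^dh_0^{-1}u}{v}$. By \eqref{eq:zbeta} and (F3), the image of $\sigma\circ z$ contains $\sigma(p_d+\bar p_d)=2\sigma(p_d)$. If $d$ is large, then $hh_0^{-1}$ is not a $d$th power for any $h\neq h_0$ in the support of $p$. So $k^d$ is the only element of divisibility $d$ in the support of $p_d$, and the $d$th coordinate of $2\sigma(p_d)$ is $2n\neq 0$. Thus the image is not contained in finitely many summands, and it has infinite rank.

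A conjugation-invariant homomorphism sends the normal closure of a finite set to a finitely generated group. This gives the last assertion.
\end{proof}

\section{Computing the image of \boldmath$\Psi$}\label{sec:psi}

We recall the definition from \cite{CF}. Let $G=\Gamma^2$, with lower central series $G\supset G_2\supset G_3$. Then $G/G_2=B$, and $G_2/G_3\cong\bwedge^2B$ by $[s,s']\mapsto\tilde s\wedge\tilde s'$. Here exterior powers are taken over $\Z$. For $f\in\Mag_g$ and $y\in G$, the value $\Psi(f)(\tilde y)$ is the class of $f(y)y^{-1}$ in $\bwedge^2B$.

\begin{proposition}\label{prop:psi}
Let $u,v\in G$ satisfy $\form{\tilde u}{\tilde v}=0$. Then $f=[P_u,P_v]$ lies in $\Mag_g$, and for all $y\in G$
\[\Psi(f)(\tilde y)\equiv\sum_{h\in H}\big((\tilde y\cdot h\tilde v)\,h\tilde u-(\tilde y\cdot h\tilde u)\,h\tilde v\big)\wedge h\tilde\omega\pmod{\bwedge^2W}.\]
\end{proposition}

\begin{proof}
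We have $z(f)=0$ by Proposition~\ref{prop:push}, so $f\in\Mag_g$. Let $N\subset G$ be the normal closure of $\omega$ in $\Gamma$. We compute in $E=G/G_3[N,N]$, whose commutator subgroup is central and equal to $\bwedge^2B/\bwedge^2W$. The image of $G_2N$ in $E$ is abelian, and we write it additively. Conjugation by $s\in G$ on $E$ depends only on $\tilde s$, and for $n\in N$ it is given by $sns^{-1}=n+\tilde s\wedge\tilde n$.

For $\gamma\in\Gamma$ we have $P_u(\gamma)\in u\gamma u^{-1}N$, and $P_u$ fixes $\omega$. So modulo $[N,N]$, the element $P_u(\gamma\omega\gamma^{-1})$ is the conjugate of $\gamma\omega\gamma^{-1}$ by $[u,\gamma]$. The class of $[u,\gamma]$ in $B$ is $(1-[\gamma])\tilde u$. It follows that for all $n\in N$,
\[P_u(n)=n+\tilde u\wedge\tilde n-D_u(\tilde n),\]
where $D_u$ is the $\Z$-linear map on $W$ with $D_u(h\tilde\omega)=h\tilde u\wedge h\tilde\omega$.

Write $P_u(y)=n_u\,uyu^{-1}$ and $P_v(y)=n_v\,vyv^{-1}$ with $n_u,n_v\in N$. By Proposition~\ref{prop:push}, $\tilde n_u=-\sum_h(\tilde y\cdot h\tilde u)\,h\tilde\omega$, and similarly for $\tilde n_v$. The same proposition shows that $P_u(v)$ and $v$ have the same class in $B$. Hence in $E$
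\begin{align*}
P_uP_v(y)&=P_u(n_v)\,(vn_uv^{-1})\,(vu)y(vu)^{-1}\\
&=\big(n_u+n_v+\tilde u\wedge\tilde n_v+\tilde v\wedge\tilde n_u-D_u(\tilde n_v)\big)\,(vu)y(vu)^{-1}.
\end{align*}
Only the term $D_u(\tilde n_v)$ changes when $u$ and $v$ are exchanged. Setting $y'=P_vP_u(y)$, we conclude that
\[f(y')y'^{-1}=D_v(\tilde n_u)-D_u(\tilde n_v).\]
This is the right side of the asserted formula. That expression is unchanged when $y$ is replaced by $y'$, because $\tilde y'-\tilde y\in W$. As $y'$ ranges over all of $G$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psi}]
Let $u$ be a simple loop bounding a one-holed torus. By \eqref{eq:comm} its class in $A$ is nonzero. Since the pairing on $V$ is nondegenerate, there is $y\in G$ with $\tilde y\cdot\tilde u\neq 0$. For each $k\in H$ with $k\neq 1$, let $v_k$ be a conjugate of $u$ with $\tilde v_k=k\tilde u$. By (F5) we have $\form{\tilde u}{\tilde v_k}=0$, so Proposition~\ref{prop:psi} applies to $f_k=[P_u,P_{v_k}]$.

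The group $A=B/W$ is free abelian, so
\[(B\wedge W)/\bwedge^2W\cong A\otimes_\Z W=\bigoplus_{h\in H}A\otimes h\tilde\omega.\]
The component of $\Psi(f_k)(\tilde y)$ in the summand with $h=1$ is
\[(\tilde y\cdot k\tilde u)\,\tilde u-(\tilde y\cdot\tilde u)\,k\tilde u\in A.\]
Since $A$ is a torsion-free $R$-module, the translates of $\tilde u$ are linearly independent over $\Z$. As $\tilde y\cdot\tilde u\neq 0$, the elements $\Psi(f_k)$ are linearly independent as well.
\end{proof}

\end{document}
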